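\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\cX{{\mathcal X}}
\def\cT{{\mathcal T}}
\def\w{\omega}

\begin{document}

\title{Graphs with $m$ edges and average degree $d$ are determined\\
by their subgraphs with $O(m/\log d)$ edges}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The {\it $k$-edge-deck} of a graph is the multiset of its spanning subgraphs
with $k$ edges, taken up to isomorphism. We prove that a graph with $m$ edges
and average degree $d\ge2$ is determined by its $k$-edge-deck whenever
$Cm/\log d\le k\le m$, where $C$ is an absolute constant. Thus a fraction
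$1-\varepsilon$ of the edges may be deleted once the average degree exceeds a
constant depending only on $\varepsilon$. The classical bound of M\"uller and
of Godsil, Krasikov, and Roditty needs cards with about $n\log n$ edges, where
$n$ is the number of vertices. It follows that Manvel's conjecture on
reconstruction from smaller cards holds for the line graphs of these graphs,
even when all but a fraction $\varepsilon$ of the vertices are deleted.
\end{abstract}

\section{Introduction}

Delete $\ell$ vertices from an $n$-vertex graph in all possible ways, and record
the isomorphism types of the results with multiplicity. This record is the
{\it $(n-\ell)$-deck}, and its members are {\it cards}. The graph is
{\it $\ell$-reconstructible} if no other graph leaves the same record. The
Reconstruction Conjecture of Kelly and Ulam concerns $\ell=1$. Its extension to
smaller cards is the subject of the survey~\cite{KW}.

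\begin{conjecture}[{\rm Manvel~\cite{Man}}]\label{manvel}
For each $\ell$, all sufficiently large graphs are $\ell$-reconstructible.
\end{conjecture}

N\'ydl~\cite{Ny} showed that the required number of vertices is not linear in
$\ell$. In particular families one can still hope to discard a constant
fraction of the graph. Kostochka, Nahvi, West, and Zirlin~\cite{KNWZa} proved
that acyclicity can be read from the deck when $n\ge2\ell+1$, apart from the
case $(n,\ell)=(5,2)$. Improving a bound of Groenland, Johnston, Scott, and
Tan~\cite{GJST}, they also proved that trees are $\ell$-reconstructible when
$n\ge6\ell+11$~\cite{KNWZb}.

We show that when edges are deleted instead of vertices, almost the whole graph
can be discarded. The only hypothesis is a constant lower bound on the average
degree. The {\it $k$-edge-deck} of a graph is the multiset of isomorphism types
of its spanning subgraphs with $k$ edges. A graph with $m$ edges is
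{\it $\ell$-edge-reconstructible} if its $(m-\ell)$-edge-deck determines it.

\begin{theorem}\label{main}
There is a constant $C$ such that every graph with $m$ edges and average degree
$d\ge2$ is determined by its $k$-edge-deck whenever $Cm/\log d\le k\le m$.
\end{theorem}

\begin{corollary}\label{edge}
For $0<\varepsilon<1$ there exists $d_0$ such that every graph with $m$ edges
and average degree at least $d_0$ is $\ell$-edge-reconstructible for all
$\ell\le(1-\varepsilon)m$.
\end{corollary}

Hemminger~\cite{Hem} showed that for $\ell=1$ the edge problem is the vertex
problem for line graphs. The same translation gives Conjecture~\ref{manvel} for
the line graphs of these graphs, with cards of nearly arbitrary relative size.

\begin{corollary}\label{line}
For $0<\varepsilon<1$ there exists $d_1$ such that if $G$ has $m$ edges and
average degree at least $d_1$, then the line graph of $G$ is
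$\ell$-reconstructible for all $\ell\le(1-\varepsilon)m$.
\end{corollary}

Harary~\cite{Har} conjectured that every graph with at least four edges is
$1$-edge-reconstructible. Lov\'asz~\cite{Lov} proved this for graphs with more
than $\frac12\binom n2$ edges, and M\"uller~\cite{Mul} proved it for graphs with
more than $n\log_2n$ edges. Godsil, Krasikov, and Roditty~\cite{GKR} extended
M\"uller's theorem to smaller cards: the $k$-edge-deck determines an $n$-vertex
graph when $2^k>n!$ (see also~\cite{ACKR}). This is the closest earlier result.
It is stronger than Theorem~\ref{main} for dense graphs, but it says nothing
about graphs with $o(n\log n)$ edges.

In that range, the published results known to us need further hypotheses. For
$\ell=1$, Caunter and Nash-Williams assumed that the average degree is at least
about $2\log_2\Delta$, where $\Delta$ is the maximum degree (see~\cite{Bon}).
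Pyber~\cite{Pyb} treated large Hamiltonian graphs.

Theorem~\ref{main} says nothing when $d$ is small, so it settles neither
Harary's conjecture nor Manvel's in full. It also leaves a gap. A cycle of
length $2t$ and two disjoint cycles of length $t$ have the same
$(t-1)$-edge-deck, and so do their complements. Thus cards with $n/2$ edges,
which is $m/d$, may be needed. We know no example that needs more than a
constant times this.

\begin{problem}
Is there a constant $C$ such that every $n$-vertex graph with $m$ edges is
determined by its $k$-edge-deck whenever $Cn\le k\le m$?
\end{problem}

The results of M\"uller and his successors rest on bounding the number of
embeddings of a spanning subgraph, often a spanning tree; see~\cite{KLT}. That
number can be $n^{\Omega(n)}$ when many small pieces of the graph hang from a
few vertices of high degree. We therefore embed only a core of the graph and
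count the small pieces by type. Counting pieces is in the spirit of the
counting lemma in~\cite{KNWZa}. The new difficulties are that pieces occur at
all scales, lie inside one another, and may occur in many identical copies.

Section~\ref{Spoly} restates the problem in terms of polynomials and fixes a
hierarchy of vertex sets. Section~\ref{Spiece} defines the pieces and bounds
the ways of rearranging the vertices from which they hang. Section~\ref{Stype}
contains the induction that proves Theorem~\ref{main}, and Section~\ref{Sline}
treats line graphs.

\section{Polynomials, Levels, and Blocks}\label{Spoly}

Graphs are finite and simple, logarithms have base $2$, and the constants
implied by $O(\cdot)$ are absolute. For a graph $F$ without isolated vertices,
$s(F,G)$ is the number of subgraphs of $G$ isomorphic to $F$; they need not be
induced. Graphs $G$ and $H$ are {\it $k$-equivalent} if $s(F,G)=s(F,H)$ whenever
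$F$ has at most $k$ edges. A subgraph with $j$ edges lies in $\binom{m-j}{k-j}$
members of the $k$-edge-deck. Hence for $1\le k\le m$, graphs with the same
$k$-edge-deck are $k$-equivalent and have the same numbers of vertices and edges.

Fix a vertex set $V$, and take a variable $x_e$ for each pair $e$ of vertices.
We evaluate a polynomial at a graph on $V$ by setting $x_e=1$ for edges and
$x_e=0$ for nonedges. A {\it copy} of $G$ is a graph on $V$ isomorphic to $G$.

\begin{lemma}\label{poly}
Suppose that a polynomial $f$ of degree at most $k$ vanishes on all copies of
$H$, is nonnegative on all copies of $G$, and is positive on some copy of $G$.
Then $G$ and $H$ are not $k$-equivalent.
\end{lemma}
\begin{proof}
Sum $f(\pi X)$ over all permutations $\pi$ of $V$. A monomial whose variables
form the graph $F$ contributes a fixed multiple of $s(F,X)$. The sum is thus a
linear combination of the counts $s(F,X)$ with $|E(F)|\le k$. It is positive
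for $X=G$ and zero for $X=H$.
\end{proof}

We will prove the following statement.

\begin{theorem}\label{tech}
Let $G$ and $H$ be nonisomorphic connected graphs with $n$ vertices, $m$ edges,
and the same degree list. Let $a$ be a positive integer, let $L=2^a$, and let
$A\ge\max\{16,2Lm/n\}$. Then $G$ and $H$ are not $k$-equivalent for some $k$ with
$$k=O\left(\frac ma+n\log A+\frac{Lm}{\log A}\right).$$
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main} from Theorem~\ref{tech}]
We show that $k$-equivalent graphs $G$ and $H$ with $n$ vertices and $m$ edges
are isomorphic when $k\ge Cm/\log d$. This is clear when $k\ge m$, so by
enlarging $C$ we may assume that $d$ is large. Since $k\ge n$, the counts of
stars show that $G$ and $H$ have the same degree list.

Add a dominating vertex to each graph. A count $s(F,\cdot)$ in the new graph is
a polynomial of degree at most $|E(F)|$ in the old graph, invariant under
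permutations of $V$. As in Lemma~\ref{poly}, the new graphs are therefore
$k$-equivalent. They are connected, and they are isomorphic only if $G\cong H$.
They have at most $2m$ edges and average degree $d'\ge d$. Apply
Theorem~\ref{tech} to them with $a=\lfloor\frac14\log d'\rfloor$ and
$A=2^{\sqrt{d'}}$. Each of its three terms is $O(m/\log d)$.
\end{proof}

{\bf Until the end of Section~\ref{Stype}, the graphs $G,H$ and the numbers
$a,L,A$ are those of Theorem~\ref{tech}.} Note that $A\ge L$.

\begin{definition}
Given $b\in\{1,\dots,a\}$, the {\it thresholds} are the numbers
$D_i=2^bL^{i-1}$ for $i\ge1$. The {\it level} $\lambda(v)$ of a vertex $v$ is
the number of thresholds not exceeding its degree $d(v)$. Its {\it weight} is
$\w(v)=D_{\lambda(v)+1}$. Let $U_i$ be the set of vertices with level at least
$i$. For $S\subseteq V$ let $\w(S)=\sum_{v\in S}\w(v)$, and let $M=\w(V)$.
\end{definition}

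We have $d(v)<\w(v)\le Ld(v)$, so $M\le2Lm\le An$. As $b$ varies, the values of
$D_{\lambda(v)}$ with $\lambda(v)\ge1$ are distinct powers of $2$ not exceeding
$d(v)$. They sum to less than $2d(v)$. We may therefore fix $b$ so that
\begin{equation}\label{shift}
\sum_{v\in U_1}D_{\lambda(v)}\le\frac{4m}a .
\end{equation}

\begin{definition}
Let $X$ be a copy of $G$ or $H$. An {\it $i$-block} of $X$ is the vertex set of
a component of $X-U_i$, and a {\it block} is an $i$-block for some $i\ge1$. The
{\it hierarchy} of $X$ consists of the levels of the vertices together with the
family of $i$-blocks for each $i$. The {\it height} of a block $K\ne V$ is the
largest $i$ such that $K$ is an $i$-block; we then write $\delta(K)=D_i$.
\end{definition}

Since $X$ is connected, $V$ is a block. A {\it neighbor} of a block is a vertex
outside it that is adjacent to a vertex in it.

\begin{lemma}\label{blocks}
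Any two blocks are nested or disjoint, and no edge joins disjoint blocks. The
height of a block $K\ne V$ is the least level of a neighbor of $K$. If $K'$ and
$K$ are blocks with $K'\subsetneq K$, then the neighbors of $K'$ with least
level lie in $K$, and $\delta(K')\le\w(K)$.
\end{lemma}
\begin{proof}
Each $i$-block lies in an $(i+1)$-block, so blocks are nested or disjoint. A
connected set is an $i$-block exactly when it avoids $U_i$ and all its
neighbors lie in $U_i$. This gives the formula for the height. It also shows
that each neighbor of a block has higher level than every vertex in the block,
so disjoint blocks cannot be adjacent.

Since $K$ is connected, $K'$ has a neighbor $u$ in $K$. Any neighbor of $K'$
outside $K$ has higher level than $u$. Finally, $\delta(K')\le\w(u)\le\w(K)$.
\end{proof}

A polynomial of low degree suffices to fix the entire hierarchy.

\begin{lemma}\label{hier}
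There is a polynomial $f_0$ of degree at most $4m/a+n$ that is nonnegative on
all copies of $G$ and $H$ and positive on some of them, such that all copies on
which it is positive have the same hierarchy.
\end{lemma}
\begin{proof}
Let $c_i(X)$ be the number of $i$-blocks of $X$. Choose a copy $X_0$ of $G$ or
$H$ with $(c_1,c_2,\dots)$ lexicographically least. Working outward from the
smallest blocks, build a spanning tree $T_0$ of $X_0$ that induces a connected
subgraph on every block. With $\lambda$ and $U_1$ referring to $X_0$, let
$$f_0(X)=\prod_{e\in T_0}x_e\prod_{v\in U_1}\binom{d_X(v)}{D_{\lambda(v)}}.$$
The bound on the degree follows from~\eqref{shift}, and $f_0(X_0)>0$.

Suppose that $f_0(X)>0$. No vertex has lower level in $X$ than in $X_0$. Since
the degree lists agree, so do all the levels. Since $X$ contains $T_0$, each
$i$-block of $X_0$ lies in an $i$-block of $X$. Thus $c_i(X)\le c_i(X_0)$ for
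all $i$. By the choice of $X_0$ equality holds, and the $i$-blocks coincide.
\end{proof}

{\bf From now on, $\cX$ is the set of all copies of $G$ and $H$ having this
hierarchy.} Levels, weights, blocks, and heights are the same for all members
of $\cX$.

\section{Pieces, Types, and Links}\label{Spiece}

\begin{definition}
For a block $K$, let $W(K)=A\,\w(K)$. A block $K\ne V$ is {\it small} if
$W(K)^4\le\delta(K)$. A {\it piece} is a small block or the set $V$. The
{\it children} of a piece $K$ are the maximal small blocks properly contained
in $K$. The {\it core} $B(K)$ is the set of vertices of $K$ in no child.

Write $B=B(K)$. Let $\Omega_i(K)$ be the partition of $B$ whose parts are the
single vertices of $B\cap U_i$ and the nonempty intersections of $B$ with
$i$-blocks. Let $\nu_i(K)=|\Omega_i(K)|$ if $B$ meets $U_i$, and let
$\nu_i(K)=0$ otherwise.
\end{definition}

By Lemma~\ref{blocks}, the children of $K$ are pairwise nonadjacent, and each
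has a neighbor in $B$. Hence the cores are nonempty. They partition $V$, so
there are at most $n$ pieces. Also, if $B$ avoids $U_i$, then so does $K$, and
$\Omega_i(K)=\{B\}$.

\begin{lemma}\label{sums}
With the sums taken over all pieces $K$,
$$\sum_K\frac{\w(K)}{\log W(K)}\le\frac{2M}{\log A}
\qquad\text{and}\qquad
\sum_K\nu_i(K)\le\min\left\{n,\frac{AM}{D_i^{1/4}}\right\}.$$
\end{lemma}
\begin{proof}
If $K'$ is a child of $K$, then $W(K')^4\le\delta(K')\le W(K)$. Along the chain
of pieces containing a given vertex, $\log W$ is thus at least $\log A$ and
grows by a factor of at least $4$ at each step. This yields the first bound.

Suppose that $B(K)$ meets $U_i$. An $i$-block $Q$ that meets $B(K)$ is a proper
subset of $K$, so it is not small. Hence $A\,\w(Q)>D_i^{1/4}$. The piece $K$ is
the smallest piece containing $Q$, so $Q$ arises for only one $K$. These
$i$-blocks and the single vertices of $U_i$ are pairwise disjoint sets, each of
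weight at least $D_i^{1/4}/A$. This yields the second bound.
\end{proof}

\begin{definition}
A {\it filling} of a piece $K$ is the set of edges meeting $K$ in some member
of $\cX$. Let $K_1$ and $K_2$ be equal or disjoint pieces. Fillings of $K_1$
and $K_2$ have the same {\it type} if some bijection from $K_1$ to $K_2$
carries one onto the other, with all endpoints outside $K_1$ left fixed.

A filling $Y$ of $K$ contains a filling $Y_{K'}$ of each child $K'$. Let
$y_P(Y)$ be the number of children $K'$ such that $Y_{K'}$ has type $P$.
\end{definition}

Thus a type remembers the actual neighbors of the piece, but not the names of
the vertices inside it.

\begin{lemma}\label{swap}
Suppose that a bijection from $K_1$ to $K_2$ shows that two fillings have the
same type. If $K_1\ne K_2$, extend it to $K_2$ by its inverse. The resulting
permutation of $V$, fixing all other vertices, preserves the hierarchy.
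\end{lemma}
\begin{proof}
A filling shows the degrees of the vertices in its piece and the edges among
them. Hence the bijection preserves levels and the blocks inside the pieces.
This suffices when $K_1=K_2$. Otherwise, the two pieces have the same neighbors
in the two fillings. Let $u$ be such a neighbor of least level $i$. For
$j\le i$, a $j$-block that meets either piece lies inside it. For $j>i$, both
pieces lie in the $j$-block containing $u$.
\end{proof}

Let $\Pi_K$ be the group of permutations that preserve the hierarchy and fix
every vertex outside $K$. By Lemma~\ref{swap}, the types of fillings of $K$ are
the orbits of $\Pi_K$. The lemma also shows that two children having one
possible type in common have the same possible types, weight, and height. We
may therefore speak of the weight and height of a type.

\begin{definition}
The {\it link graph} $J(Y)$ of a filling $Y$ of $K$ has vertex set $B(K)$. Two
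vertices are adjacent in $J(Y)$ if they are adjacent in $Y$ or are neighbors of
a common child. A tree on $B(K)$ is {\it fitted} if it induces a connected
subgraph on every part of every $\Omega_i(K)$.
\end{definition}

\begin{lemma}\label{link}
Each vertex $v$ has degree less than $\w(v)^2$ in $J(Y)$. The parts of
$\Omega_i(K)$ avoiding $U_i$ are the vertex sets of the components of
$J(Y)-U_i$. Moreover, $J(Y)$ has a fitted spanning tree, and at most $\nu_i(K)$
edges of a fitted tree meet $U_i$.
\end{lemma}
\begin{proof}
A child $K'$ adjacent to $v$ has at most $\w(K')$ neighbors, and
$\w(K')\le\delta(K')\le\w(v)$. Since $d(v)<\w(v)$, the bound on the degree
follows.

An edge of $J(Y)-U_i$ comes from a path avoiding $U_i$, because a child has
lower levels than its neighbors. Conversely, if $Q$ is an $i$-block, then
$Q\cap K$ is connected or empty. Since children are pairwise nonadjacent, a
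path in $Q\cap K$ between core vertices yields a walk in $J(Y)-U_i$.

Each $\Omega_i(K)$ refines $\Omega_{i+1}(K)$, so a fitted tree can be built
outward from the smallest parts. Contracting the parts of $\Omega_i(K)$ in a
fitted tree leaves a tree on $|\Omega_i(K)|$ vertices that retains every edge
meeting $U_i$.
\end{proof}

We next bound the number of ways in which symmetries can permute the vertices
of high level. The fact about primes in the next proof is classical; it
underlies the isomorphism test of Luks~\cite{Luks}.

\begin{lemma}\label{primes}
Let $J$ be a connected graph with maximum degree at most $\Delta$, where
$\Delta\ge2$. Let $\Gamma$ be a group of automorphisms of $J$ permuting a family
of $q$ disjoint vertex sets, one of which is a single vertex. Then $\Gamma$
induces at most $\Delta^{O(q)}$ permutations of the family.
\end{lemma}
\begin{proof}
The stabilizer of that vertex has index at most $q$. An automorphism of prime
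order $p>\Delta$ that fixes a vertex also fixes its neighbors, and hence fixes
every vertex. Thus no prime exceeding $\Delta$ divides the order of the
stabilizer. The order of the group it induces divides $q!$, so it is at most
$\prod_{p\le\Delta}p^{q/(p-1)}$. Mertens' estimate
$\sum_{p\le\Delta}(\log p)/(p-1)=O(\log\Delta)$ completes the proof.
\end{proof}

For a piece $K$ with core $B$, let $I(K)$ be the set of $i$ such that
$D_i\ge A^4$ and $B$ meets $U_i$. The height of every child lies in $I(K)$. For
$i\in I(K)$, let
\begin{equation}\label{beta}
\beta_i(K)=\log W(K)+\sum_{v\in B\cap U_i}\log\w(v)
+\sum_{j:\,D_j\ge D_i^{10}}\nu_j(K)\log D_{j+1}.
\end{equation}

\begin{lemma}\label{group}
Let $J^*$ be a subgraph of a link graph of $K$ that contains a fitted spanning
tree. Let $\Gamma$ be the group of automorphisms of $J^*$ that preserve the
levels and every $\Omega_j(K)$. For $i\in I(K)$, the group $\Gamma$ induces at
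most $2^{O(\beta_i(K))}$ permutations of $B\cap U_i$.
\end{lemma}
\begin{proof}
Let $Z=B\cap U_i$. Let $\Gamma_j$ be the subgroup fixing each part of
$\Omega_j(K)$ as a set. We have $\Gamma_j\le\Gamma_{j+1}$, and
$\Gamma_j=\Gamma$ when $\nu_j(K)=0$.

Let $S$ be a part of $\Omega_{j+1}(K)$ with more than one vertex. The graph
$J^*[S]$ is connected, and by Lemma~\ref{link} its maximum degree is at most
$D_{j+1}^2$. Either $S$ contains a vertex of $U_j$, or by Lemma~\ref{link} it
is a single part of $\Omega_j(K)$. Applying Lemma~\ref{primes} to the parts of
$\Omega_j(K)$ inside each such $S$ gives
$$[\Gamma_{j+1}:\Gamma_j]\le D_{j+1}^{O(\nu_j(K))}.$$

Let $g$ be least such that $D_g\ge D_i^{10}$. Since $L\le D_i$, we have
$D_g\le D_i^{11}$. Apply Lemma~\ref{primes} to the vertices of $Z$ inside each
part of $\Omega_g(K)$. It shows that $\Gamma_g$ induces at most $D_g^{O(|Z|)}$
permutations of $Z$. Multiply this by the indices above for $j\ge g$, and note
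that $\w(v)\ge D_i$ for $v\in Z$.
\end{proof}

\section{Selecting a Type}\label{Stype}

We will construct a polynomial that singles out one type. We first define a
bound for its degree and show that this bound is small.

Let $c$ be a large absolute constant. For a piece $K$ with core $B$, let
\begin{align*}
\alpha(K)&=\frac{\w(B)}A+\log W(K)+a|B|+a\sum_{i\ge1}\nu_i(K),\\
t(K)&=c\,\alpha(K)+c\sum_{i\in I(K)}\frac{D_i\,\beta_i(K)}{A^2\log D_i}.
\end{align*}

\begin{lemma}\label{tsum}
$\sum_Kt(K)=O(n\log A+M/\log A)$.
\end{lemma}
\begin{proof}
We use Lemma~\ref{sums} throughout. Considering separately the cases
$\w(K)\le A$ and $\w(K)>A$ gives $\log W(K)=O(\log A+\w(K)/\log W(K))$. Since
$M\le An$ and $a\le\log A$,
$$a\sum_i\sum_K\nu_i(K)\le an\sum_i\min\{1,A^2D_i^{-1/4}\}=O(n\log A).$$
Hence $\sum_K\alpha(K)$ satisfies the claimed bound.

For $D_i\ge A^4$, the numbers $D_i/\log D_i$ grow by a factor of at least $3/2$
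at each step. A sum of them is therefore within a constant factor of its last
term. We treat the three terms of~\eqref{beta} in turn.

For the first, let $D$ be the largest $D_i$ with $i\in I(K)$, so $D\le\w(B)$.
The contribution of $K$ is $O(D\log W(K)/(A^2\log D))$. If $D\ge W(K)^{1/2}$,
then this is $O(\w(B)/A^2)$. Otherwise it is $O(W(K)^{1/2}\log W(K)/A^2)$, which
is $O(\w(K)/\log W(K))$. The total is $O(M/\log A)$.

In the second term, a vertex $v$ appears only when $D_i\le\w(v)$. It
contributes $O(\w(v)/A^2)$, for a total of $O(M/A^2)$.

For fixed $i$, the third term summed over all pieces is at most
$$AM\sum_{j:\,D_j\ge D_i^{10}}D_j^{-1/4}\log D_{j+1}=O(AM/D_i^2).$$
Multiplying by $D_i/A^2$ and summing over $i$ gives $O(M/A)$.
\end{proof}

Types that occur many times need separate treatment. For each pair $(w,\delta)$
arising as $(\w(K'),\delta(K'))$ for a small block $K'$, we will choose a power
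of $2$ called $r(w,\delta)$ such that
\begin{equation}\label{rrange}
\frac\delta{(Aw)^3}\le r(w,\delta)\le\frac\delta{(Aw)^2}.
\end{equation}
Since $\delta\ge(Aw)^4$, we have $r(w,\delta)\ge\delta^{1/4}$. For a type $P$
with these parameters, write $r(P)=r(w,\delta)$.

\begin{definition}
Let $Y$ be a filling of $K$. A type $P$ is {\it heavy} in $Y$ if
$y_P(Y)\ge r(P)$, and otherwise it is {\it light}. Suppose that the child $K'$
has type $P$ in $Y$. Let $\rho_Y(K')=2\w(K')r(P)/y_P(Y)$ if $P$ is heavy, and
let $\rho_Y(K')=0$ if $P$ is light. Define recursively
$$\Phi(Y)=t(K)+\sum_{K'}\bigl(1+\rho_Y(K')+\Phi(Y_{K'})\bigr),$$
where the sum is over the children of $K$.
\end{definition}

The number $\Phi(Y)$ depends only on the type of $Y$, so we also write
$\Phi(P)$ for a type $P$. Each member of $\cX$ is a filling of $V$.

\begin{lemma}\label{phi}
The numbers $r(w,\delta)$ can be chosen so that
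$\Phi(X)=O(n\log A+M/\log A)$ for all $X\in\cX$.
\end{lemma}
\begin{proof}
Take one member of $\cX$ from each of its at most two isomorphism classes.
There are at least $\frac12\log(Aw)$ choices for $r(w,\delta)$. For a fixed
small block $K'$ with these parameters, the values of $\rho(K')$ under the
different choices sum to at most $4w$, because the powers of $2$ not exceeding
$y_P$ sum to at most $2y_P$. Their average is thus at most
$8\w(K')/\log W(K')$.

For each pair $(w,\delta)$, make a choice for which the total of $\rho$ over
the corresponding blocks of the chosen graphs is at most its average. By
Lemma~\ref{sums}, the total of $\rho$ over all small blocks is then
$O(M/\log A)$. There are at most $n$ pieces, so Lemma~\ref{tsum} completes the
proof.
\end{proof}

The next lemma is the heart of the argument. It treats many types at once
because its proof requires this for the children.

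\begin{lemma}\label{select}
Let $\cT$ be a nonempty set of at most $W(K)^4$ types of fillings of a piece
$K$. There are a type $P\in\cT$ and a $\Pi_K$-invariant polynomial of degree at
most $\Phi(P)$, in the variables for pairs meeting $K$, that equals $1$ on the
fillings of type $P$ and $0$ on the fillings of all other types in $\cT$.
\end{lemma}
\begin{proof}
We use induction on $|K|$. Let $B=B(K)$, and fix one {\it representative}
filling for each type in $\cT$. Every filling $Y$ whose type lies in $\cT$ is
carried to its representative $R$ by some $\sigma\in\Pi_K$.

We maintain a nonempty set of {\it survivors}, initially all these fillings. To
{\it impose} a polynomial that is nonnegative on the survivors, and positive on
at least one, means to discard the survivors on which it vanishes. The
{\it cost} of doing so is the degree of the polynomial. We will impose
polynomials until all survivors have one type $P$, at total cost at most
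$\Phi(P)$. The product of these polynomials is then positive on the survivors
and zero on the discarded fillings. Summing it over $\Pi_K$ and rescaling
proves the lemma.

We use the following standard halving device. Suppose that each survivor has a
{\it state}, and that a polynomial $y$ of degree $e$ depends only on the state
and takes $q$ values on the survivors, where $q\ge2$. Choose a value taken in
the fewest states, and impose the polynomial in $y$ that is $1$ at this value
and $0$ at the others. This costs at most $e(q-1)$ and divides the number of
states by at least $q$.

\medskip
{\bf Step 1:} {\it Fixing the edges that meet no child.}
Choose a survivor $Y_0$ and a fitted spanning tree $T$ of $J(Y_0)$. Each edge
$uv$ of $T$ is an edge of $Y_0$ or comes from a path of $Y_0$ through one child
$K'$. Such a path has length at most
$$|K'|+1\le\w(K')\le\delta(K')/A\le\min\{\w(u),\w(v)\}/A.$$
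Impose the product of the variables on all these edges and paths. Rooting $T$
and charging each edge to its end farther from the root bounds the cost by
$|B|+\w(B)/A$. Now $T\subseteq J(Y)$ for every survivor $Y$.

Let the state of $Y$ be its set of edges that meet no child. It is determined
by $R$ and the restriction of $\sigma$ to $B$, and $\sigma$ maps $T$ into
$J(R)$. There are at most $|B|$ choices for the image of the root. By
Lemma~\ref{link}, each edge $uv$ of $T$ then offers at most
$\max\{\w(u),\w(v)\}^2$ choices for the image of its far end. A vertex of level
$j$ has weight at most $L^{j+1}$, and at most $\nu_i(K)$ edges of $T$ meet
$U_i$. The logarithm of the number of states is therefore at most
$$\log|\cT|+\log|B|+2a|B|+2a\sum_{i\ge1}\nu_i(K).$$
Halve repeatedly with single variables until one state remains. The total cost
of Step 1 is $O(\alpha(K))$.

\medskip
Call a type $P$ of a child {\it settled} if $y_P$ is constant on the survivors.
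We settle the types in increasing order of height, performing Steps 2--4 for
each $i\in I(K)$. Fix $i$, and assume that all types of smaller height are
settled. Let $Z=B\cap U_i$. The state of a survivor $Y$ is now the list of the
numbers $y_P(Y)$ for the types of height $i$.

\medskip
{\bf Step 2:} {\it There are at most $2^{O(\beta_i(K))}$ states.}
Every neighbor of a child of height $i$ lies in $Z$ or outside $K$. Hence the
state of $Y$ is determined by $R$ and the restriction of $\sigma$ to $Z$.

Let $J_i(Y)$ be the part of $J(Y)$ that comes from edges within $B$ and from
children of height less than $i$. By Step 1 and our assumption, this is the same
graph $J_i$ for all survivors. Let $T_i$ be the set of edges of $T$ not in
$J_i$, and let $J^*=J_i\cup T$. Each edge of $T_i$ comes from a child of height
at least $i$, so both of its ends lie in $Z$.

The permutation $\sigma$ maps $J_i$ onto $J_i(R)$ and maps $T_i$ onto a forest
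in $J(R)[Z]$. A forest can be specified by giving each vertex a parent or no
parent. By Lemma~\ref{link}, there are at most $\prod_{v\in Z}\w(v)^2$ such
forests. If $\sigma$ and $\sigma'$ give the same $R$ and the same forest, then
$\sigma^{-1}\sigma'$ restricts to an automorphism of $J^*$ that preserves the
levels and every $\Omega_j(K)$. Lemma~\ref{group} bounds the number of
permutations of $Z$ that arise in this way. Since $|\cT|\le W(K)^4$, the claim
follows.

\medskip
{\bf Step 3:} {\it Settling the light types of height $i$.}
We first note that for a type $P$ of weight $w$, the function $y_P$ is given by
a polynomial of degree at most $2w$. Let $Y'$ be a filling of a child $K'$ with
this type. The number of edges meeting $K'$ is a linear function with values
in $\{0,\dots,w\}$, so a polynomial of degree at most $w$ tests whether it
equals $|Y'|$. Multiplying by the variables of $Y'$ gives the indicator of the
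event $Y_{K'}=Y'$. Sum over $K'$ and $Y'$.

Choose a survivor having the most heavy types of height $i$, and impose
$\binom{y_P}{r(P)}$ for each of these types. By maximality, all remaining
survivors have the same heavy types of height $i$. For every survivor $Y$, the
cost is at most the sum of $\rho_Y(K')$ over the children of height $i$.

If $P$ is light, then $y_P$ now takes at most $r(P)$ values. While some light
type of height $i$ is unsettled, halve with $y_P$. Suppose that $P$ has weight
$w$ and that $y_P$ takes $q$ values. We pay at most $2w(q-1)$ and reduce the
logarithm of the number of states by at least $\log q$. By~\eqref{rrange},
$$\frac{2w(q-1)}{\log q}=O\left(\frac{w\,r(P)}{\log r(P)}\right)
=O\left(\frac{D_i}{A^2\log D_i}\right).$$
By Step 2, all these halvings together cost $O(D_i\beta_i(K)/(A^2\log D_i))$.

\medskip
{\bf Step 4:} {\it Settling the heavy types of height $i$.}
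Suppose that some type of height $i$ is still unsettled. Let $K_1$ be a child
that can have this type. By Lemma~\ref{blocks}, the type has a neighbor $u$ of
level exactly $i$, and $u\in B$. Let $\cT'$ be the set of unsettled types of
$K_1$ that have $u$ as a neighbor.

The types in $\cT'$ are heavy in every survivor, and they share one value $r$
of $r(P)$. Each of them accounts for at least $r$ edges at $u$. Since
$d(u)<LD_i$, we obtain from~\eqref{rrange} that
$$|\cT'|\le\frac{LD_i}r\le L\,W(K_1)^3\le W(K_1)^4.$$
The induction hypothesis therefore applies to $K_1$ and $\cT'$. It gives a type
$P\in\cT'$ and a polynomial $p$ of degree at most $\Phi(P)$.

Using Lemma~\ref{swap}, transfer $p$ to a polynomial $p_{K'}$ for every child
$K'$ with the same possible types as $K_1$. Summing over these children, let
$$g=\sum_{K'}p_{K'}\sum_{v\in K'}x_{uv}.$$
Since $p$ is invariant, it has a single value $p(P')$ on each type $P'$ of
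$K_1$. Let $e(P')$ be the number of edges at $u$ in that type. Then
$g=\sum_{P'}p(P')e(P')y_{P'}$. On the survivors, the settled types contribute a
constant to this sum. An unsettled type outside $\cT'$ has $e(P')=0$, and a
type in $\cT'$ other than $P$ has $p(P')=0$. Thus $g$ differs from $e(P)y_P$ by
a constant, and $e(P)>0$.

It follows that $y_P$ agrees on the survivors with a polynomial of degree at
most $\Phi(P)+1$. Let $\mu$ be the largest value of $y_P$ on the survivors, and
use this polynomial to impose $\binom{y_P}\mu$. This settles $P$ at cost at most
$\mu(\Phi(P)+1)$, and every remaining survivor has exactly $\mu$ children of
type $P$. Repeat until all types of height $i$ are settled.

\medskip
At the end, the survivors have the same edges not meeting children and the
same number of children of each type. Hence they all have one type. Let $Y$ be
one of them. For a suitable absolute constant $c$, Step 1 and the halvings in
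Step 3 cost at most $t(K)$. The rest of Step 3 costs at most
$\sum_{K'}\rho_Y(K')$, and Step 4 costs at most $\sum_{K'}(1+\Phi(Y_{K'}))$.
The total is at most $\Phi(Y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tech}]
Let $f_0$ be as in Lemma~\ref{hier}. The types of fillings of $V$ are the
isomorphism classes in $\cX$. Let $\cT$ be the set of those containing a graph
on which $f_0$ is positive, so $1\le|\cT|\le2$. Lemma~\ref{select} gives a
polynomial $p$. After exchanging the names of $G$ and $H$ if necessary, $f_0p$
satisfies the hypotheses of Lemma~\ref{poly}. By Lemmas~\ref{hier}
and~\ref{phi}, its degree is $O(m/a+n\log A+M/\log A)$. Finally, $M\le2Lm$.
\end{proof}

This completes the proof of Theorem~\ref{main}. Corollary~\ref{edge} follows
with $d_0=\max\{2,2^{C/\varepsilon}\}$.

\section{Line Graphs}\label{Sline}

We use two classical theorems. Beineke~\cite{Bei} characterized line graphs by
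forbidden induced subgraphs with at most six vertices. Whitney~\cite{Whi} proved
that two connected graphs with isomorphic line graphs, each having an edge, are
isomorphic unless they are $K_3$ and $K_{1,3}$.

\begin{proof}[Proof of Corollary~\ref{line}]
Delete the isolated vertices of $G$, and replace each component $K_3$ by
$K_{1,3}$. The line graph does not change, and the average degree remains at
least $3d_1/4$. Let $n$ and $d$ be the order and average degree of the new
graph, which we still call $G$. Let $k=m-\ell$. For large $d_1$ we have
$n\ge4$ and $k\ge\max\{3n,Cm/\log d\}$.

Consider any $m$-vertex graph with the same $k$-deck as the line graph of $G$.
The two graphs have the same number of induced copies of every graph with at
most $k$ vertices. By Beineke's theorem, the second graph is the line graph of
some graph $H$. We may assume that $H$ has no isolated vertex and no component
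$K_3$. By Whitney's theorem, $s(F,G)=s(F,H)$ for every connected $F$ with at
most $k$ edges, except possibly for $K_3$ and $K_{1,3}$. For these two graphs,
the sum of the two counts agrees.

Taking $F=K_{1,n}$ shows that $H$ has maximum degree less than $n$. In either
graph, each triangle meets at least one other edge, and fewer than $3n$ edges
in all. For a fixed triangle, the sum of $(-1)^{|S|-1}$ over the nonempty sets
$S$ of other edges meeting it equals $1$. Summing over all triangles expresses
their number as a fixed linear combination of counts of connected graphs with
between $4$ and $3n$ edges. Hence $s(K_3,G)=s(K_3,H)$, and the counts of
$K_{1,3}$ also agree. The counts of stars now give $G$ and $H$ the same degree
list, so $H$ has $n$ vertices.

Finally, suppose that $F$ is the disjoint union of $F_1$ and $F_2$ and has at
most $k$ edges. Group the pairs consisting of a copy of $F_1$ and a copy of
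$F_2$ by their union. This expresses $s(F_1,\cdot)s(F_2,\cdot)$ as a positive
multiple of $s(F,\cdot)$ plus a combination of counts of graphs with fewer
components and at most $k$ edges. By induction on the number of components,
$G$ and $H$ are $k$-equivalent. The proof of Theorem~\ref{main} in
Section~\ref{Spoly} now gives $G\cong H$.
\end{proof}

\end{document}
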